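\documentclass{amsart}
\usepackage{a4wide,amssymb,mathtools}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}

\newtheorem{theorem}{Theorem}
\newtheorem*{theoremnonumber}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\title[Digits in Several Bases]{Quasi-Power Law for Digits in Several Bases and
the Weak Form of Graham's Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Graham asked whether $\binom{2n}{n}$ is coprime to $105$ for infinitely many $n$.
We prove that this holds up to a factor $n^{o(1)}$, a statement previously
available for three primes only when they are sufficiently large. It follows
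from a quasi-power law for the digits of an integer in any number of
multiplicatively independent bases. The main tool is an entropy inequality resembling
the higher dimensional Berry--Esseen inequality of Heuberger and Kropf.
\end{abstract}

\maketitle

\section{Introduction}
The expansions of an integer in multiplicatively independent bases are expected
to behave like independent random strings. Central binomial coefficients provide
a classical test case. By Kummer's theorem, an odd prime $p$ does not divide
$\binom{2n}{n}$ if and only if all digits of $n$ in base $p$ are less than $p/2$.
Independence therefore predicts that about $N^{\gamma}$ integers $n<N$ make
$\binom{2n}{n}$ coprime to $3\cdot5\cdot7$, where
\begin{equation}\label{eq:105}
  \gamma=\frac{\log2}{\log3}+\frac{\log3}{\log5}+\frac{\log4}{\log7}-2=0.0259\ldots,
\end{equation}
see Pomerance~\cite{Pomerance}. Graham's problem asks whether there are
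infinitely many such $n$. For two odd primes, the answer is positive by Erd\H{o}s,
Graham, Ruzsa and Straus~\cite{EGRS}. For more primes, the strongest result we
know of concerns a weak form of the problem, in which a factor $n^\varepsilon$ is
tolerated.

\begin{theoremnonumber}[Bloom and Croot~\cite{BC}]
  Let $p_1,\ldots,p_m$ be distinct primes which are sufficiently large in terms
  of $m$, and let $\varepsilon>0$. For infinitely many $n$, the largest divisor
  of $\binom{2n}{n}$ composed of $p_1,\ldots,p_m$ is at most $n^\varepsilon$.
\end{theoremnonumber}

This improved on Croot, Mousavi and Schmidt~\cite{CMS}, whose primes also had to
be large in terms of $\varepsilon$. Neither result covers $3$, $5$, $7$.
Conditional results were obtained by Yu~\cite{Yu}.

Upper bounds are much better understood. They are the subject of Furstenberg's
slicing conjecture~\cite{Furstenberg}, proved by Shmerkin~\cite{Shmerkin} and
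Wu~\cite{Wu}. See Austin~\cite{Austin} for a third proof, Corso and
Shmerkin~\cite{CS} for higher rank, and \cite{BY,GMR} for integer versions. These
theorems do not produce integers with prescribed digits.

We prove the matching lower bound, for all pairwise multiplicatively independent
bases and down to the threshold predicted by independence. This solves the weak
form of Graham's problem with the exponent~\eqref{eq:105}. The general result is
Theorem~\ref{th:main} below. Section~\ref{sec:inequality} contains the entropy
inequality on which it rests, and Section~\ref{sec:examples} the applications.
After some geometric preparation in Section~\ref{sec:background}, the inequality
is proved in Section~\ref{sec:proof-inequality} and Theorem~\ref{th:main} in
Section~\ref{sec:proof-main}.

Throughout, $m\ge2$, and $q_1,\ldots,q_m\ge2$ are integers such that
$\log q_i/\log q_j$ is irrational for $i\ne j$. We put $Q=\max q_j$ and
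$\ell_j=\lceil\log N/\log q_j\rceil$. The digit of $q_j^i$ in the base $q_j$
expansion of $n$ is $\delta_{j,i}(n)$. Distances refer to the maximum norm.
Unless indicated otherwise, implicit constants depend only on the bases and on
the weights introduced next.

\begin{theorem}\label{th:main}
  For $1\le j\le m$, let $w_j\colon\{0,\ldots,q_j-1\}\to(0,1]$ have maximum $1$.
  Set
  \begin{equation}\label{eq:gamma}
    d_j=\frac{\log\sum_a w_j(a)}{\log q_j},\qquad \gamma=1-\sum_{j=1}^m(1-d_j).
  \end{equation}
  For non-negative integers $b_1,\ldots,b_m$, let
  \begin{equation*}
    S(N)=\sum_{0\le n<N}\ \prod_{j=1}^m\ \prod_{0\le i<\ell_j}
    w_j\bigl(\delta_{j,i}(n+b_j)\bigr).
  \end{equation*}
  If $\gamma\ge0$, then
  \begin{equation}\label{eq:main}
    S(N)=N^{\gamma+o(1)}
  \end{equation}
  as $N\to\infty$. If $\gamma<0$, then $S(N)\le N^{o(1)}$. Both estimates are
  uniform in $b_1,\ldots,b_m$.
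\end{theorem}

Up to normalisation, $S(N)/N$ is the joint moment generating function of the
digit counts. By \eqref{eq:main}, it is a quasi-power with exponent $\log N$ and
agrees with the product of its marginals. The error factor $N^{o(1)}$ is coarser
than the one assumed in the quasi-power theorems of \cite{Hwang,HK}.

The condition $\gamma\ge0$ is optimal for the uniform statement. Indeed, if each
$b_j$ consists of digits of weight $1$, then $n=0$ alone contributes $1$. The new
part of the theorem is the lower bound, which appears to be new even for $m=2$.
We claim no novelty for the upper bound. We include its short proof because the
lower bound needs it in a uniform, weighted form.

Letting weights tend to zero gives the following consequence.

\begin{corollary}\label{cor:digits}
  Let $\emptyset\ne D_j\subseteq\{0,\ldots,q_j-1\}$ and
  $\gamma=1-\sum_j(1-\log\abs{D_j}/\log q_j)$. Let $A(N,\varepsilon)$ be the
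  number of $0\le n<N$ such that $\delta_{j,i}(n)\notin D_j$ for at most
  $\varepsilon\log N$ pairs $(j,i)$ with $0\le i<\ell_j$.
  \begin{enumerate}
  \item If $\gamma>0$, then $A(N,\varepsilon)\ge N^{\gamma-o(1)}$ for every fixed
    $\varepsilon>0$.
  \item For every $\eta>0$, there is an $\varepsilon>0$ such that
    $A(N,\varepsilon)\le N^{\max(\gamma,0)+\eta}$ for large $N$.
  \end{enumerate}
\end{corollary}

The method does not remove the exceptional digits, so it does not answer
Graham's original question. It also gives no rate for the $o(1)$-terms.

Our entropy inequality resembles an inequality of Heuberger and Kropf~\cite{HK}. They control a
multivariate distribution through a non-linear expression which compares it with
products of its marginals, and they treat the remaining lower dimensional
marginals by recursion. Their inequality itself is of no use for our events,
whose probability is a negative power of $N$. We work with entropy
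rather than characteristic functions.

Several ideas are borrowed. Magnifying a line and passing to a stationary
limit is due to Furstenberg~\cite{Furstenberg}. That the direction of the line
has zero entropy, although two points of the line determine it, is the mechanism
behind \cite{Wu,Austin}. Entropies of projections are added over scales as in
Hochman and Shmerkin~\cite{HS}, and osculating flags are familiar from restricted
projection theorems~\cite{GGW}. Lemma~\ref{le:most} uses the blowing-up principle
of~\cite{AGK}. As in \cite{CMS,BC}, integers are built block by block.

\section{An Entropy Inequality}\label{sec:inequality}
We need coordinates adapted to the lines along which the bases interact.

Let $\lambda=(1/\log q_j)_{j}$, and let $G$ be the closure of $\R\lambda$ in
$\R^m/\Z^m$. This is a subtorus which projects onto each coordinate circle. We
represent its elements in $[0,1)^m$ and call them \emph{phases}. For
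$\theta\in\R^m$, put
\begin{equation*}
  v(\theta)=(q_1^{-\theta_1},\ldots,q_m^{-\theta_m}).
\end{equation*}
The tangent space of $G$ is a rational subspace containing $\lambda$. It thus
contains a rational vector $r$ without zero coordinates, which we fix. By
multiplicative independence, the numbers $\xi_j=-r_j\log q_j$ are pairwise
distinct.

\begin{definition}
  For $\theta,y\in\R^m$, let $Y^\theta(y)=(Y_0,\ldots,Y_{m-1})$ be the unique
  solution of
  \begin{equation*}
    y_j=v_j(\theta)\sum_{i=0}^{m-1}Y_i\xi_j^i,\qquad 1\le j\le m.
  \end{equation*}
  We write $Y_{\ge i}=(Y_i,\ldots,Y_{m-1})$; this vector is empty for $i=m$.
\end{definition}

Thus $Y_{\ge1}$ identifies the line of direction $v(\theta)$ through $y$, and
$Y_0$ is the parameter along this line.

Shannon entropy and mutual information are denoted by $H$ and $I$. For a vector
$x$, we write $[x]_\rho=\lfloor x/\rho\rfloor$, taken coordinate-wise.

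\begin{theorem}\label{th:entropy}
  Let $\theta$ be Haar distributed on $G$ and let $z$ be a random point of
  $[0,1]^m$, with any joint distribution. Let $Y=Y^\theta(z)$, $1\le i\le m-1$,
  $0<\varepsilon\le1/2$ and $\rho=e^{-\tau}$ with $\tau>0$. Let $z'$ be a
  conditionally independent copy of $z$ given $\theta$ and
  $[Y_{\ge i}]_{\rho^2}$. Put $Y'=Y^\theta(z')$ and
  \begin{equation*}
    \sigma=\P\bigl(\abs{Y'_{i-1}-Y_{i-1}}<\rho^\varepsilon\bigr).
  \end{equation*}
  Then
  \begin{equation}\label{eq:entropy}
    \begin{aligned}
      (m-i)\tau-H\bigl([Y_{\ge i}]_{\rho^2}\mid[Y_{\ge i}]_\rho,\theta\bigr)
      &\le 2I\bigl([z]_{\rho^2};\theta\bigr)\\
      &\quad+(m-i-1)\tau-H\bigl([Y_{\ge i+1}]_{\rho^2}\mid[z]_\rho,\theta\bigr)\\
      &\quad+(\varepsilon+\sigma)\tau+O(1).
    \end{aligned}
  \end{equation}
\end{theorem}

To iterate this inequality, we need a setting which is invariant under a change
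of scale. For a phase $\theta$ and $t>0$, write
$\theta+t\lambda=e+\theta^+$ with $e\in\Z^m$ and a phase $\theta^+$. A
\emph{block of type $(\theta,t)$} is an $m$-tuple of digit strings, the $j$th
having base $q_j$ and length $e_j$. Its \emph{cell} is the closed box of all
$y\in[0,1]^m$ whose coordinates have expansions starting with these strings. The
sides of the cell lie between $e^{-t}/Q$ and $Qe^{-t}$. The \emph{magnification}
of the block is the affine map of the cell onto $[0,1]^m$ with linear part
$\operatorname{diag}(q_j^{e_j})$. This linear part sends $v(\theta)$ to
$e^tv(\theta^+)$.

A \emph{state} is a pair $(\theta,L)$, where $\theta$ is a phase and $L$ is a
line of direction $v(\theta)$ meeting $[0,1]^m$. A \emph{path with step $T$} is a
sequence $(\theta_k,L_k,a_k)_{k\ge0}$ with the following properties:
$(\theta_k,L_k)$ is a state, $a_k$ is a block of type $(\theta_k,T)$ whose cell
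meets $L_k$, $\theta_{k+1}=\theta_k^+$, and $L_{k+1}$ is the image of $L_k$ under
the magnification of $a_k$. Here and below, a subscript on a phase of a path
denotes time. We write $A_k=(a_0,\ldots,a_{k-1})$. By concatenation, the paths of
length $k$ starting at $(\theta_0,L_0)$ correspond to the blocks of type
$(\theta_0,kT)$ whose cells meet $L_0$.

\begin{corollary}\label{cor:stationary}
  Consider a stationary random path with step $T$ such that $\theta_0$ is Haar
  distributed and
  \begin{equation*}
    \beta_k:=\E\Bigl(\max_a\P(A_k=a\mid\theta_0,L_0)\Bigr)\to0 .
  \end{equation*}
  Then, as $k\to\infty$,
  \begin{equation*}
    H(A_k\mid\theta_0)-H(A_k\mid\theta_0,L_0)\ge(m-1)kT-o(k).
  \end{equation*}
\end{corollary}

Let us compare \eqref{eq:entropy} with \cite[Theorem~2]{HK}. Its left hand side
measures how far a marginal of dimension $m-i$ is from being uniform. The first
term on the right compares the joint law of $z$ and $\theta$ with the product of
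its marginals. It resembles the operator $\Lambda$ of~\cite{HK}, which for two
variables is $h(s,t)-h(s,0)h(0,t)$. The second line is the defect of a marginal
of lower dimension, and the third line is an error term. Our marginals form a
chain, so no summation over partitions is required.

The recursion is what avoids transcendence conjectures. For $m\ge3$, the torus
$G$ is not known to have dimension $m$, even for the bases $3$, $5$, $7$. We only
move the phase in the direction $r$ and gain one dimension in each of $m-1$
steps.

\section{Examples of Simultaneous Digit Conditions}\label{sec:examples}

\subsection{Central Binomial Coefficients}
\begin{corollary}\label{cor:Graham}
  Let $p_1,\ldots,p_m$ be distinct odd primes with
  \begin{equation*}
    \gamma:=1-\sum_{j=1}^m\frac{\log(2p_j/(p_j+1))}{\log p_j}>0,
  \end{equation*}
  and let $B(n)$ be the largest divisor of $\binom{2n}{n}$ composed of these
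  primes. For every $\varepsilon>0$, at least $N^{\gamma-o(1)}$ integers $n<N$
  satisfy $B(n)\le n^\varepsilon$. No larger exponent is valid for all
  $\varepsilon>0$.
\end{corollary}

The summands are less than $0.37$ for $p=3$, less than $0.32$ for $p=5$ and less
than $0.29$ for $p\ge7$. Hence the corollary applies to any three odd primes. For
$3$, $5$, $7$, the exponent is~\eqref{eq:105}.

\begin{proof}
  By Kummer's theorem, the exponent of $p_j$ in $\binom{2n}{n}$ is the number of
  carries in the addition $n+n$ in base $p_j$. Take $q_j=p_j^R$. Let $D_j$
  consist of the strings of $R$ digits at most $(p_j-1)/2$, except for the string
  in which all digits equal $(p_j-1)/2$. The corresponding exponent $\gamma_R$ in
  Corollary~\ref{cor:digits} tends to $\gamma$; let $R$ be so large that
  $\gamma_R>0$.

  A string in $D_j$ never passes a carry on to the next string. It contains no
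  carry at all unless it receives one. So each $q_j$-ary digit outside $D_j$
  causes at most $2R$ carries. Corollary~\ref{cor:digits} thus provides
  $N^{\gamma_R-o(1)}$ integers $n<N$ with $B(n)\le N^{\varepsilon\gamma_R/2}$. We
  discard those below $N^{\gamma_R/2}$ and let $R\to\infty$.

  Conversely, each $p_j$-ary digit exceeding $p_j/2$ causes a carry. The last
  assertion therefore follows from the second part of Corollary~\ref{cor:digits}.
\end{proof}

\subsection{Digit Sums and Digit Frequencies}
Let $s_q(n)$ be the sum of digits in base $q$. Choose $w_j(a)$ proportional to
$e^{t_ja}$. As $\gamma=1$ for $t=0$, Theorem~\ref{th:main} gives
\begin{equation*}
  \frac1N\sum_{n<N}\exp\Bigl(\sum_{j}t_js_{q_j}(n)\Bigr)=N^{u(t)+o(1)},\qquad
  u(t)=\sum_{j}\frac{1}{\log q_j}\log\Bigl(\frac1{q_j}\sum_{a<q_j}e^{t_ja}\Bigr),
\end{equation*}
for all real $t$ in a neighbourhood of the origin.

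One may also prescribe all digit frequencies. Let $\pi_j$ be a probability vector
on the digits in base $q_j$, and assume that
$\gamma=1-\sum_j(1-H(\pi_j)/\log q_j)>0$. Then for every $\varepsilon>0$, at least
$N^{\gamma-o(1)}$ integers $n<N$ have frequencies within $\varepsilon$ of $\pi_j$
among their $\ell_j$ lowest digits, for all $j$ simultaneously. To see this, apply
Corollary~\ref{cor:digits} in the bases $q_j^R$ to the strings whose frequencies
are within $\varepsilon/2$ of $\pi_j$. There are at least $e^{RH(\pi_j)-o(R)}$ of
them, and we let $R\to\infty$.

\section{Geometric Background of the Coordinates}\label{sec:background}
The coordinates $Y^\theta$ were chosen because a small change of the phase feeds
each coordinate into the next one.

\begin{lemma}\label{le:coordinates}
  Let $\theta\in[0,1)^m$, $0\le s\le\rho\le1$, $\varphi=\theta-sr\in\R^m$ and
  $1\le i\le m-1$. For $\norm{y}\le1$, put $D=Y^\theta(y)$ and
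  $\widetilde D=Y^\varphi(y)$. Then $\widetilde D=D+O(\rho)$, and the following
  hold.
  \begin{enumerate}
  \item If $D_{\ge i}=O(\rho^2)$, then
    $\widetilde D_i=s\widetilde D_{i-1}+O(\rho^2)$ and
    $\widetilde D_{\ge i+1}=O(\rho^2)$.
  \item If $\widetilde D_i=O(\rho)$ and $\widetilde D_{\ge i+1}=O(\rho^2)$, then
    $D_i=O(\rho)$ and $D_{\ge i+1}=O(\rho^2)$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  Regard $D$ and $\widetilde D$ as polynomials of degree less than $m$. As
  $v_j(\theta)=v_j(\varphi)e^{s\xi_j}$, their values at $\xi_j$ differ by the
  factor $e^{s\xi_j}$. Hence $\widetilde D=\exp(sM)D$, where $M$ is
  multiplication by $X$ modulo $\prod_j(X-\xi_j)$. For $k\ge1$, we have
  $(MD)_k=D_{k-1}+O(\abs{D_{m-1}})$. Since $D=O(1)$, it follows that
  $\widetilde D=D+O(\rho)$ and
  \begin{equation*}
    \widetilde D_k=D_k+sD_{k-1}+O(\rho\abs{D_{m-1}}+\rho^2).
  \end{equation*}
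  This gives the first assertion. Exchanging $D$ with $\widetilde D$ and $s$ with
  $-s$ gives the second.
\end{proof}

The coordinates also behave well under magnification. If $y^+$ is the image of
$y$ under the magnification of a block of type $(\theta,t)$, then
\begin{equation}\label{eq:magnification}
  Y^\theta(y)=C+e^{-t}\,Y^{\theta^+}(y^+),
\end{equation}
where the vector $C$ depends only on $\theta$ and the block. This follows from
$q_j^{e_j}v_j(\theta)=e^tv_j(\theta^+)$.

\section{Proof of the Entropy Inequality}\label{sec:proof-inequality}
We repeatedly use the following fact: if the conditions leave only $O(1)$ values
for a discrete variable, then its conditional entropy is $O(1)$.

\begin{proof}[Proof of Theorem~\ref{th:entropy}]
  We may assume that $\rho$ is small. Let $s$ be uniform on $[0,\rho]$ and
  independent of $(\theta,z,z')$. Put
  \begin{equation*}
    \varphi=\theta-sr,\qquad Z=[z]_{\rho^2},\qquad Z'=[z']_{\rho^2},\qquad
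    U=[s]_{\rho^2}.
  \end{equation*}
  For $\psi\in\{\theta,\varphi\}$, let
  $B^\psi(y)=\bigl([Y_i^\psi(y)]_\rho,[Y^\psi_{\ge i+1}(y)]_{\rho^2}\bigr)$. By
  construction, the first part of Lemma~\ref{le:coordinates} applies to
  $y=z'-z$. We estimate $H(Z'\mid Z,\varphi)$ from both sides.

  We start with the upper bound. By the lemma, $B^\varphi(z')$ takes $O(1)$ values
  given $(Z,\varphi)$. It also takes $O(1)$ values given $(Z',\varphi)$. Thus
  \begin{equation*}
    H(Z'\mid Z,\varphi)\le H(Z'\mid B^\varphi(z'),\varphi)+O(1)
    \le H(Z')-H(B^\varphi(z')\mid\varphi,s)+O(1).
  \end{equation*}
  The pairs $(\varphi,s)$ and $(\theta,s)$ determine each other, and
  $(z',\theta,s)$ has the same law as $(z,\theta,s)$. By the second part of the
  lemma, $B^\theta(z)$ takes $O(1)$ values given $B^\varphi(z)$, $\theta$ and $s$.
  Therefore,
  \begin{equation}\label{eq:above}
    H(Z'\mid Z,\varphi)\le H(Z)-H(B^\theta(z)\mid\theta)+O(1).
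  \end{equation}

  For the lower bound, the chain rule gives
  \begin{equation}\label{eq:chain}
    H(Z'\mid Z,\varphi)=H(Z'\mid Z,\varphi,U)+H(U\mid Z,\varphi)
    -H(U\mid Z,Z',\varphi).
  \end{equation}
  In the first term, we add $s$ and $[Y_{\ge i}]_{\rho^2}$ to the conditions.
  Conditional independence then yields
  \begin{equation}\label{eq:term1}
    H(Z'\mid Z,\varphi,U)\ge H(Z\mid[Y_{\ge i}]_{\rho^2},\theta)
    \ge H(Z\mid\theta)-H([Y_{\ge i}]_{\rho^2}\mid\theta).
  \end{equation}

  By invariance of the Haar measure, $\varphi\bmod\Z^m$ is independent of $s$. As
  $\lfloor\varphi\rfloor$ takes $O(1)$ values, we get $I(U;\varphi)=O(1)$.
  Moreover, $I(U;Z\mid\varphi)\le I(Z;(\varphi,s))=I(Z;\theta)$. Hence the second
  term satisfies
  \begin{equation}\label{eq:term2}
    H(U\mid Z,\varphi)\ge\tau-I(Z;\theta)-O(1).
  \end{equation}

  The triple $(Z,Z',\varphi)$ determines $\widetilde D=Y^\varphi(z'-z)$ up to
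  $O(\rho^2)$. Outside an event of probability $\sigma$, the lemma gives
  $\abs{\widetilde D_{i-1}}\ge\rho^\varepsilon/2$ and
  $s=\widetilde D_i/\widetilde D_{i-1}+O(\rho^{2-\varepsilon})$. This leaves
  $O(\rho^{-\varepsilon})$ values for $U$. So the third term satisfies
  \begin{equation}\label{eq:term3}
    H(U\mid Z,Z',\varphi)\le(\varepsilon+\sigma)\tau+O(1).
  \end{equation}

  From \eqref{eq:above}--\eqref{eq:term3}, we obtain
  \begin{equation*}
    H([Y_{\ge i}]_{\rho^2}\mid\theta)\ge H(B^\theta(z)\mid\theta)
    +(1-\varepsilon-\sigma)\tau-2I(Z;\theta)-O(1).
  \end{equation*}
  Given $\theta$, each of $B^\theta(z)$ and $[z]_\rho$ leaves $O(1)$ values for
  $[Y_{\ge i}]_\rho$. Consequently,
  \begin{equation*}
    H(B^\theta(z)\mid\theta)\ge H([Y_{\ge i}]_\rho\mid\theta)
    +H([Y_{\ge i+1}]_{\rho^2}\mid[z]_\rho,\theta)-O(1).
  \end{equation*}
  The last two inequalities imply \eqref{eq:entropy}.
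\end{proof}

Next, we show that the mutual information is negligible for a stationary path. We
write $\theta=\theta_0$. Conditioning on $\theta$ is the same as conditioning on
any $\theta_k$.

\begin{lemma}\label{le:information}
  For a stationary random path, we have $I(A_k;\theta)=o(k)$. Furthermore,
  $I((a_n,\ldots,a_{n+k-1});A_n\mid\theta)=o(k)$ uniformly in $n$.
\end{lemma}
\begin{proof}
  By stationarity, $H(a_n\mid A_n,\theta)$ decreases to a limit $h$. Thus
  $H(A_k\mid\theta)=kh+o(k)$. The second mutual information is at most
  $H(A_k\mid\theta)-kh$, which proves the second assertion.

  Now fix $k$. By martingale convergence, there is a $\rho>0$ with
  $H(A_k\mid[\theta]_\rho)\le H(A_k\mid\theta)+1$. The phases evolve by a
  rotation, so $([\theta_{\nu k}]_\rho)_{0\le\nu<n}$ takes $O_\rho(n^m)$ values.
  Conditioning on this sequence yields
  \begin{equation*}
    H(A_{nk})\le n\bigl(H(A_k\mid\theta)+1\bigr)+O_\rho(\log 2n).
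  \end{equation*}
  Letting first $n$ and then $k$ tend to infinity, we find
  $\limsup H(A_n)/n\le h$. This proves the first assertion.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:stationary}]
  Let $z$ be the common point of the cells of all $A_k$. It lies on $L_0$. Put
  $Y=Y^\theta(z)$, $\rho_k=e^{-kT}$ and
  \begin{equation*}
    g_i(k)=H([Y_{\ge i}]_{\rho_k}\mid\theta),\qquad 1\le i\le m.
  \end{equation*}
  Given $A_k$, the variable $[z]_{\rho_k}$ takes $O(1)$ values. Given $\theta$ and
  $[z]_{\rho_k}$, so does $A_k$. By \eqref{eq:magnification}, stationarity and the
  second part of Lemma~\ref{le:information}, we have
  \begin{equation}\label{eq:component}
    H([Y_{\ge i}]_{\rho_{n+k}}\mid A_n,\theta)\ge g_i(k)-o(k)
  \end{equation}
  uniformly in $n$. As $(A_n,\theta)$ leaves $O(1)$ values for
  $[Y_{\ge i}]_{\rho_n}$, it follows that $g_i(n+k)\ge g_i(n)+g_i(k)-o(k)$.
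  Iterating this for fixed $k$ shows that
  $\liminf_n g_i(n)/n\ge g_i(k)/k-o(1)$. Hence the limits
  \begin{equation*}
    \alpha_i=\lim_{k\to\infty}\frac{g_i(k)}{kT}
  \end{equation*}
  exist. Clearly, $\alpha_m=0$.

  We prove $\alpha_i\ge\alpha_{i+1}+1$ successively for $i=1,\ldots,m-1$. Apply
  Theorem~\ref{th:entropy} with $\tau=kT$ and fixed $\varepsilon$. By
  Lemma~\ref{le:information}, the mutual information is $o(k)$. Using
  \eqref{eq:component} with $n=k$ and index $i+1$, we get
  \begin{equation*}
    \alpha_i\ge\alpha_{i+1}+1-\varepsilon-\sigma-o(1).
  \end{equation*}
  It remains to show that $\sigma\to0$ as $k\to\infty$.

  Let $i=1$ and fix $n$. For large $k$, the event defining $\sigma$ forces
  $\norm{z-z'}\le\rho_n$. A ball of radius $\rho_n$ meets $O(1)$ cells of type
  $(\theta,nT)$. Since $Y_{\ge1}$ is a function of $(\theta,L_0)$, Jensen's
  inequality gives
  \begin{equation*}
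    \sigma=O\Bigl(\E\max_a\P\bigl(A_n=a\mid\theta,[Y_{\ge1}]_{\rho_{2k}}\bigr)\Bigr)
    =O(\beta_n).
  \end{equation*}
  As $n$ is arbitrary, $\sigma\to0$.

  Let $i\ge2$. By conditional independence and the previous step,
  \begin{equation*}
    H([Y'_{i-1}]_{\rho_{2k}}\mid z,\theta)=g_{i-1}(2k)-g_i(2k)\ge(2-o(1))\tau.
  \end{equation*}
  Distinguishing whether or not the event defining $\sigma$ occurs, we see that
  the same entropy is at most $(2-\varepsilon\sigma)\tau+O(1)$. Again,
  $\sigma\to0$.

  We conclude that $\alpha_1\ge m-1$. Finally,
  \begin{equation*}
    I(A_k;L_0\mid\theta)\ge I(A_k;[Y_{\ge1}]_{\rho_k}\mid\theta)=g_1(k)-O(1).
    \qedhere
  \end{equation*}
\end{proof}

\section{Proof of the Quasi-Power Law}\label{sec:proof-main}
The weight $w(a)$ of a block $a$ is the product of the weights of its digits. The
total weight of the blocks of type $(\theta,t)$ is
\begin{equation}\label{eq:total}
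  \prod_j q_j^{d_je_j}=\exp\bigl((\gamma+m-1)t+O(1)\bigr).
\end{equation}
For all but countably many $T$, no non-trivial character of $G$ is trivial at
$T\lambda$, so that the rotation by $T\lambda$ is uniquely ergodic on $G$. We only
use such steps $T$.

We first explain how stationary paths arise.

\begin{lemma}\label{le:limit}
  For an unbounded set of integers $K$, let a random path of length $K$ with step
  $T$ be given. Its steps may carry labels $c_k$ from a fixed finite set. Shift the
  path by an independent time which is uniform on $\{0,\ldots,K-1\}$.

  Along a subsequence, the shifted paths converge in distribution to a stationary
  labelled path with Haar distributed phase. For each $k$, the value of
  $H(A_k\mid\theta_0,L_0)$ for the limit is at least the limit superior of its
  values along the subsequence.
\end{lemma}
\begin{proof}
  A state is described by $\theta$ and the bounded vector $Y_{\ge1}$, and there are
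  finitely many blocks. So a convergent subsequence exists, and its limit is
  stationary. The phase is Haar distributed by unique ergodicity. In particular,
  almost surely no coordinate of any phase is $0$ or $1$. Away from these values,
  the conditions defining a path are closed, so they hold in the limit.

  For the limit, $H(A_k\mid\theta_0,L_0)$ is the infimum of the entropies of $A_k$
  conditioned on finite partitions of the states with boundaries of measure zero.
  Each of these entropies is the limit of the corresponding ones along the
  subsequence. This gives the last assertion.
\end{proof}

Let $F(t)$ be the supremum, over all states $(\theta,L)$, of the total weight of
the blocks of type $(\theta,t)$ whose cells meet $L$.

\begin{lemma}\label{le:upper}
  We have $F(t)\le\exp\bigl((\max(\gamma,0)+o(1))t\bigr)$.
\end{lemma}
\begin{proof}
  The function $F$ is locally bounded and at least $1$. Magnification shows that
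  $F(t+t')\le F(t)F(t')$. So $\gamma^*=\lim t^{-1}\log F(t)$ exists. We assume
  $\gamma^*>0$ and have to show $\gamma^*\le\gamma$.

  Fix $T$. For each $K$, take a state for which the paths of length $K$ have total
  weight at least $F(KT)/2$. Choose one of these paths with probability
  proportional to its weight. Then
  \begin{equation*}
    \sum_{n<K}\bigl(H(a_n\mid A_n)+\E\log w(a_n)\bigr)=\gamma^*KT+o(K).
  \end{equation*}
  The state at time $n$ is a function of $A_n$. Averaging over windows of length
  $k$, we see that the limit from Lemma~\ref{le:limit} satisfies
  \begin{equation}\label{eq:extremal}
    H(A_k\mid\theta_0,L_0)+\E\log w(A_k)\ge\gamma^*kT.
  \end{equation}

  By Gibbs' inequality, a random block $A$ taking values in a set of total weight
  $W$ satisfies $H(A)+\E\log w(A)\le\log W$. Given $(\theta_0,L_0)$, we split off a
  most likely value of $A_k$, whose weight is at most $1$, and apply Gibbs'
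  inequality to the other values. This bounds the left hand side of
  \eqref{eq:extremal} by $\log2+(1-\beta_k)\log F(kT)$. As $\gamma^*>0$, we get
  $\beta_k\to0$.

  Corollary~\ref{cor:stationary} and \eqref{eq:extremal} now give
  \begin{equation*}
    H(A_k\mid\theta_0)+\E\log w(A_k)\ge(\gamma^*+m-1)kT-o(k).
  \end{equation*}
  By Gibbs' inequality and \eqref{eq:total}, the left hand side is at most
  $(\gamma+m-1)kT+O(1)$.
\end{proof}

The next aim is a lower bound for most lines. It will be obtained by translating
lines by vectors with few non-zero digits, so we have to control carries. For a
digit string $x$, let $\nu_R(x)$ be the number of occurrences of $R$ equal
consecutive digits, overlaps included.

\begin{lemma}\label{le:carry}
  Let $x$ and $x'$ be strings of $e$ digits in base $q$, read as integers. Suppose
  that $x'-x$ is congruent modulo $q^e$ to a sum of $k$ terms $cq^i$ with integers
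  $\abs{c}<q$ and $i\ge0$. Then $x$ and $x'$ differ in at most $(R+1)k+\nu_R(x)$
  positions.
\end{lemma}
\begin{proof}
  Two terms with the same exponent $i$ can be replaced by at most two terms with
  exponents $i$ and $i+1$. Terms with exponent at least $e$ can be dropped. So we
  may assume that the exponents are distinct. All carries in the addition then lie
  in $\{-1,0,1\}$.

  Consider a changed position which is neither one of the exponents nor among the
  $R$ positions above one of them. A non-zero carry has passed through the $R$
  positions below it. The digits of $x$ in these positions are thus all $0$ or all
  $q-1$.
\end{proof}

Until the proof of Theorem~\ref{th:main}, assume $\gamma\ge0$, and put
$\kappa=1/(10m)$. For given $\theta$ and $T$, each $y\in\R^m$ defines a block of
type $(\theta,T)$, formed by the leading digits of $y\bmod\Z^m$. Let $w(y)$ be its
weight, and let $w^-(y)$ be the minimum of $w(y')$ over
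$\norm{y'-y}\le(Q+1)e^{-T}$.

\begin{lemma}\label{le:most}
  For every $\eta>0$, there is a $\chi>0$ such that for all large $T$ and all
  phases $\theta$,
  \begin{equation}\label{eq:most}
    \int_0^{\kappa/4}w^-(y+uv(\theta))\,du\ge e^{(\gamma-1-\eta)T}
  \end{equation}
  holds for all $y\in[0,1)^m$ outside a set of measure at most $e^{-\chi T}$.
\end{lemma}
\begin{proof}
  If a block is drawn with probability proportional to its weight, its digits are
  independent. No digit value has probability more than some constant $p<1$. By
  Markov's inequality, at least half of the total weight is carried by a set
  $\mathcal R$ of blocks whose strings all satisfy $\nu_R=O(p^RT)$. Let $w_R(y)$ be
  $w(y)$ if the block of $y$ is in $\mathcal R$, and $0$ otherwise. Put
  \begin{equation*}
    \Phi(y)=\int_0^{\kappa/4}w_R(y+uv(\theta))\,du.
  \end{equation*}
  By \eqref{eq:total}, the mean of $\Phi$ over $[0,1)^m$ is
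  $e^{(\gamma-1)T+O(1)}$. By Lemma~\ref{le:upper}, we have
  $\Phi=O(e^{-T}F(T))\le e^{(\gamma-1)T+o(T)}$ everywhere. So the set $\mathcal E$ on
  which $\Phi$ is at least half its mean has measure at least $e^{-o(T)}$.

  Let $f(y)$ be the least number of digits in which the block of $y$ differs from
  the block of a point of $\mathcal E$. For uniform $y$, this is a function of
  $n=O(T)$ independent digits, and each digit changes it by at most $1$.
  McDiarmid's inequality~\cite{McDiarmid} states that each of the events
  $f-\E f\ge x$ and $f-\E f\le-x$ then has probability at most $e^{-2x^2/n}$. From
  $\P(f=0)\ge e^{-o(T)}$, we obtain $\E f=o(T)$. For fixed $\zeta>0$ and large $T$,
  it follows that $\P(f>\zeta T)\le e^{-\chi T}$ with some $\chi=\chi(\zeta)>0$.

  Let $f(y)\le\zeta T$, and let $y_0\in\mathcal E$ attain this distance. Suppose
  that the block of $y_0+uv(\theta)$ is in $\mathcal R$ and that
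  $\norm{y'-y-uv(\theta)}\le(Q+1)e^{-T}$. In each base, the strings of $y'$ and of
  $y_0+uv(\theta)$ satisfy the hypothesis of Lemma~\ref{le:carry} with
  $k\le\zeta T+O(1)$. The two blocks hence differ in $O(R\zeta T+R+p^RT)$ digits.
  Changing a digit changes the weight by a bounded factor. Choosing first $R$ large
  and then $\zeta$ small, we get
  \begin{equation*}
    w^-(y+uv(\theta))\ge e^{-\eta T/2}\,w_R(y_0+uv(\theta))
  \end{equation*}
  for all $u$. Integration gives \eqref{eq:most}.
\end{proof}

It remains to pass from most lines to all lines. For this purpose, we construct a
random path whose choices use only a coarse description of the current line.

The \emph{core} of a box is obtained by removing the fraction $2\kappa$ at both
ends of each side. Tile $\R^m$ by the integer translates of the cells of type
$(\theta,T)$, and consider a line $y+uv(\theta)$. Its $j$th coordinate crosses the
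tiling with a period of at most $Qe^{-T}$ in $u$. Therefore,
\begin{equation}\label{eq:core}
  \text{each $u$-interval of length $Qe^{-T}$ yields a point in the core of a tile,}
\end{equation}
because each coordinate excludes at most the fraction $8\kappa$ of the interval.
For the tiling by unit cubes, the same holds with length $Q$.

A state $(\theta,L)$ is \emph{central} if $L$ meets $[\kappa,1-\kappa]^m$. Its
\emph{label} is
\begin{equation*}
  c=\bigl(\lfloor\theta+T\lambda\rfloor,\ [\theta]_\delta,\ [Y_{\ge1}]_\delta\bigr),
  \qquad\delta=\kappa'e^{-T},
\end{equation*}
where $Y_{\ge1}$ is the value of $Y^\theta_{\ge1}$ on $L$ and $\kappa'>0$ is a
small constant. The first two entries form the \emph{phase part} of $c$. There are
$O(e^{(m-1)T})$ labels with a given phase part.

For each label $c$, we fix a central state with this label as its representative.
The \emph{children} of $c$ are the blocks whose cells are met in the core by the
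line of the representative. By \eqref{eq:core}, there are at least two children if
$T$ is large. Inside the unit cube, two lines with the same label are within
$O(\delta)$ of each other. We choose $\kappa'$ so small that this distance is at
most $\kappa e^{-T}/Q$. Then the magnification of any child of $c$ maps every
central state with label $c$ to a central state.

Let $W(c)$ be the total weight of the children of $c$. We always have
$W(c)\ge e^{-O(T)}$. For fixed $\eta>0$, we call $c$ \emph{bad} if
$W(c)<e^{(\gamma-2\eta)T}$.

\begin{lemma}\label{le:bad}
  For large $T$, there are $O(e^{(m-1-\chi)T})$ bad labels with a given phase part.
\end{lemma}
\begin{proof}
  Fix a phase $\theta^*$ with this phase part. Let $c$ be a label with this phase
  part and representative $(\theta,L)$, and let
  $y_0\in L\cap[\kappa,1-\kappa]^m$. Consider the tube of all $y$ such that
  $[Y^{\theta^*}_{\ge1}(y)]_\delta$ is the third entry of $c$ and
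  $\abs{Y_0^{\theta^*}(y)-Y_0^\theta(y_0)}\le\kappa/4$. Tubes of different labels
  are disjoint. Each lies in $[0,1)^m$ and has volume of order $e^{-(m-1)T}$.

  Let $y$ be in the tube and $0\le u\le\kappa/4$. For small $\kappa'$, the point
  $y+uv(\theta^*)$ is within $e^{-T}$ of a point of
  $L\cap[\kappa/2,1-\kappa/2]^m$. By \eqref{eq:core}, it is within $(Q+1)e^{-T}$ of
  the core of a child. This child has weight at least $w^-(y+uv(\theta^*))$. A given
  child arises only for a set of $u$ of measure $O(e^{-T})$. So if $y$ satisfies
  \eqref{eq:most} for $\theta^*$, then $W(c)\ge e^{(\gamma-\eta)T-O(1)}$ and $c$ is
  not bad.

  The tubes of all bad labels thus lie in the exceptional set of
  Lemma~\ref{le:most}. Comparing volumes completes the proof.
\end{proof}

\begin{lemma}\label{le:lower}
  Let $\eta>0$ and let $T$ be sufficiently large. For all sufficiently large $K$ and
  every central state $(\theta,L)$, the blocks of type $(\theta,KT)$ whose cells
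  meet $L$ in their interior have total weight at least $e^{(\gamma-4\eta)KT}$.
\end{lemma}
\begin{proof}
  Start a path at $(\theta,L)$. If the state at time $k$ has label $c_k$, choose
  $a_k$ among its children with probability $w(a_k)/W(c_k)$. All states are
  central, so the cell of $A_K$ meets $L$ in its interior. By Jensen's inequality,
  the total weight of the possible values of $A_K$ is
  \begin{equation*}
    \E\prod_{k<K}W(c_k)\ge\exp\Bigl(\sum_{k<K}\E\log W(c_k)\Bigr).
  \end{equation*}
  Suppose that the assertion fails for arbitrarily large $K$. Then
  Lemma~\ref{le:limit} yields a stationary labelled path with
  \begin{equation}\label{eq:contradiction}
    \E\log W(c_0)\le(\gamma-4\eta)T.
  \end{equation}

  Given $\theta_0$, $L_0$, $A_k$ and $c_0,\ldots,c_k$, the block $a_k$ is still
  distributed according to the rule attached to $c_k$. Indeed, this property can be
  tested against bounded continuous functions and so passes to the limit. Every
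  label has at least two children, and there are finitely many labels. Thus
  $\beta_k\to0$ geometrically. The same property and stationarity give
  \begin{equation*}
    H(A_k\mid\theta_0,L_0)\ge kH(a_0\mid c_0),\qquad
    H(A_k\mid\theta_0)\le kH(c_0\mid\theta_0)+kH(a_0\mid c_0).
  \end{equation*}
  We subtract these inequalities and apply Corollary~\ref{cor:stationary}. The
  entropy of the random choices cancels, and we are left with
  \begin{equation}\label{eq:full}
    H(c_0\mid\theta_0)\ge(m-1)T.
  \end{equation}

  Each coordinate of $\theta_0$ is uniformly distributed. Hence $\theta_0$ almost
  surely avoids the discontinuities of the phase part, and so it determines the phase
  part of $c_0$. Let $\omega$ be the probability that $c_0$ is bad. By
  Lemma~\ref{le:bad},
  \begin{equation*}
    H(c_0\mid\theta_0)\le(m-1-\omega\chi)T+O(1).
  \end{equation*}
  Together with \eqref{eq:full}, this gives $\omega T=O(1/\chi)$. It follows that
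  $\E\log W(c_0)\ge(\gamma-2\eta)T-O_\eta(1)$. For large $T$, this contradicts
  \eqref{eq:contradiction}.
\end{proof}

We can now return to the integers.

\begin{proof}[Proof of Theorem~\ref{th:main}]
  For $t>0$, let $\theta$ be the phase congruent to $-t\lambda$. The blocks of type
  $(\theta,t)$ have lengths $e_j=\lceil t/\log q_j\rceil$. The line
  \begin{equation*}
    y(x)=\bigl(q_j^{-e_j}(x+b_j)\bigr)_{1\le j\le m},\qquad x\in\R,
  \end{equation*}
  has velocity $e^{-t}v(\theta)$. For $x\in[n,n+1)$, the block of $y(x)$ consists of
  the $e_j$ lowest digits of the numbers $n+b_j$.

  Take $t=\log N$. The points $y(n)$ with $0\le n<N$ lie in at most $2^m$ unit cubes
  and have distinct blocks. Hence $S(N)\le2^mF(t)$, and Lemma~\ref{le:upper} gives
  both upper bounds.

  Now let $\gamma\ge0$. Fix $\eta$ and $T$ as in Lemma~\ref{le:lower}, and take $t=KT$
  with $K$ maximal subject to $3Qe^{t}\le N$. By \eqref{eq:core} for unit cubes, some
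  $y(x)$ with $N/3\le x\le2N/3$ lies in the core of a unit cube. After an integer
  translation, this gives a central state. All points of the line in the interior of
  this cube have $0<x<N$. So the blocks counted in Lemma~\ref{le:lower} belong to
  distinct integers $0\le n<N$.

  For each of these integers, $O_T(1)$ further digits enter $S(N)$. They change the
  weight by a factor which is bounded in terms of $T$. Thus
  $S(N)\ge N^{\gamma-5\eta}$ for large $N$, uniformly in the $b_j$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:digits}]
  Let $b_j=0$. Put $w_j=1$ on $D_j$ and $w_j=x\in(0,1)$ elsewhere. The exponent
  $\gamma(x)$ given by \eqref{eq:gamma} is at least $\gamma$ and tends to $\gamma$ as
  $x\to0$.

  For $x=e^{-2/\varepsilon}$, the integers not counted by $A(N,\varepsilon)$
  contribute at most $1/N$ to $S(N)$. Hence $A(N,\varepsilon)\ge S(N)-1/N$, which
  proves the first part. For the second part, we use
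  $A(N,\varepsilon)\le x^{-\varepsilon\log N}S(N)$ and choose first $x$ and then
  $\varepsilon$ small.
\end{proof}

\end{document}
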